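\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\cH{\mathcal{H}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cR{\mathcal{R}}
\def\cM{\mathcal{M}}
\def\D{\mathbf{D}}
\def\Id{\mathrm{Id}}
\def\dist{\operatorname{dist}}
\newtheorem{thm}{\textsc{Theorem}}[section]
\newtheorem{lem}[thm]{\textsc{Lemma}}
\newtheorem{pro}[thm]{\textsc{Proposition}}
\newtheorem{definition}[thm]{\textsc{Definition}}

\title[]{The Free Boundary of the Three Dimensional Unstable Obstacle Problem Has Finite Area}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\tableofcontents

\section{Introduction.}

The subject of this paper is the size of the free boundary $\Gamma_u=\{u=0\}$ in the unstable obstacle problem
\begin{equation}\label{Eq}
\Delta u=-\chi_{\{u>0\}}.
\end{equation}
We consider all solutions. No minimality, stability or non-degeneracy is assumed.

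The regularity theory for (\ref{Eq}) goes back to Monneau and Weiss \cite{MW}. To describe what is known we need to name three kinds of points.

\begin{definition}
Let $u$ solve (\ref{Eq}) in an open subset of $\R^n$, and let $\Sigma(u)=\{u=|\nabla u|=0\}$. A point $z\in\Sigma(u)$ is degenerate if $u(z+rx)/r^2\to0$ as $r\to0$. It belongs to the set $S_{n-2}(u)$ of cross singularities if $u$ is not $C^{1,1}$ near $z$ and some limit of $u(z+rx)/\|u(z+r\cdot)\|_{L^2(B_1)}$ is a rotated multiple of $x_1^2-x_2^2$.
\end{definition}

In \cite{MW} it is proved that $\Sigma(u)$ has dimension at most $n-2$ if there are no degenerate points. Andersson and Weiss \cite{AW} showed that cross singularities and degenerate points both occur. Andersson, Shahgholian and Weiss described the free boundary near the points of superquadratic growth in $\R^2$ and $\R^3$ \cite{ASW1,ASW2}, and proved in \cite{ASW3} that $S_{n-2}(u)$ lies locally on a $C^1$ manifold of dimension $n-2$.

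None of these descriptions applies near a degenerate point. There Soave and Terracini \cite{ST} proved that the order of vanishing is finite, and they recorded partial regularity for arbitrary solutions as open; see \cite{FMP} for a recent account. In particular, these works do not decide whether $\Gamma_u$ has finite measure. We settle this in the physical dimensions, with a uniform bound.

\begin{thm}\label{Main}
Let $n\in\{2,3\}$ and let $u$ solve (\ref{Eq}) in $B_2\subset\R^n$, with
$$0<\|u\|_{L^2(B_2)}\le\Lambda_0\|u\|_{L^2(B_1)}.$$
Then
$$\cH^{n-1}(\Gamma_u\cap B_1)\le C(\Lambda_0).$$
In particular, for every solution $u\not\equiv0$ in a connected open subset of $\R^n$, the free boundary has locally finite $\cH^{n-1}$ measure and $\{u>0\}$ has locally finite perimeter.
\end{thm}

One might expect a companion bound for the manifolds in \cite{ASW3}. There is none.

\begin{thm}\label{Example}
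For every $n\ge2$ there are solutions $u_k$, $k\ge2$, of (\ref{Eq}) in $\R^n$ and constants $c,c'>0$ such that $ku_k\to-c|x_2|$ uniformly and
$$\cH^{n-2}\big(S_{n-2}(u_k)\cap B_1\big)\ge c'k.$$
In particular $\|u_k\|_{L^2(B_2)}/\|u_k\|_{L^2(B_1)}$ stays bounded.
\end{thm}

Theorem \ref{Main} has two classical counterparts. For the stable obstacle problem, finiteness of the free boundary measure is due to Br\'ezis and Kinderlehrer \cite{BK} and Caffarelli \cite{Caf}. Their arguments depend on the opposite sign in (\ref{Eq}). For linear equations, nodal sets are bounded in terms of doubling by the work of Donnelly and Fefferman \cite{DF}, Hardt and Simon \cite{HS} and Lin \cite{Lin}. Such a bound cannot be taken for granted in unstable problems. It is false for $\Delta u=-\chi_{\{u>0\}}+\lambda\chi_{\{u<0\}}$ for every $\lambda>0$ \cite[Theorem 1.10]{ST}. The closest result in spirit is that of Kriventsov and Weiss \cite{KW} on non-minimizing Bernoulli free boundaries.

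Non-minimizing solutions of (\ref{Eq}) appear in solid combustion \cite{MW} and as stream functions of steady vortex patches. The solutions in Theorem \ref{Example} are rows of touching patches, like those computed in \cite{PW,SS}. Rotating patches with corners were recently constructed in \cite{HTZ}.

The difficulty lies in the balls $B_r$ where $|u|$ is much smaller than $r^2$. There $\{u>0\}$ has small volume, but it may consist of layers, tubes and drops on many scales. The normalized solutions are not compact in $C^1$. By Theorem \ref{Example}, not even closeness to $-|x_3|$ makes the free boundary smooth. Moreover, below frequency two the derivative of the frequency contains a term $-\int u^+$ of the wrong sign.

We control this term in two ways. First, in $\R^3$ the set where $u^+$ is comparable to $\sup|u|$ is too sparse to be followed by any curve. This yields a Pohozaev inequality for the defect measures, and with it a corrected frequency that is monotone for all limits of normalized solutions. Second, close to $-|x_3|$ we average the frequency of $u$ itself over the layer. The good term then becomes isotropic, with exactly the constant needed to absorb the bad one.

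The first argument is three dimensional. We do not know whether Theorem \ref{Main} holds for $n\ge4$.

\section{List of notation:}
\begin{enumerate}
\item In Sections 3--6 we work in $\R^3$ and write $x=(x',x_3)$. Discs in $\R^2$ are denoted $B_r'$. The ball $kB$ is concentric with $B$ and $k$ times as large.
\item A solution is a function in $W^{2,p}_{loc}$, for all $p<\infty$, that satisfies (\ref{Eq}) a.e. Then $u_{z,r}(x)=u(z+rx)/r^2$ is also a solution.
\item $\mu=\chi_{\{u>0\}}\,dx=-\Delta u$.
\item $\cH^2_\infty(F)$ is the infimum of $\sum r_i^2$ over all coverings of $F$ by open balls of radii $r_i$.
\item $H,P,E,I,J,h,N,\nu,V$ are defined in (\ref{defs}) and (\ref{defs2}).
\item The class $\cS_\Lambda(R)$, $(M,\eta)$-small sets and $\delta$-flatness are introduced in Definitions \ref{class}, \ref{small} and \ref{flat}.
\item $\D,p,N_*,V_*,\lambda$ and $K$ are defined in Section 4, and $\omega$ in Section 5.
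\end{enumerate}

\section{Background Material and General Strategy.}

We begin with local estimates that remain useful when $u$ is very small.

\begin{lem}\label{local}
Let $u$ be a solution in $B_r(z)$ and let $m^2=r^{-3}\int_{B_r(z)}u^2$. Then
$$\sup_{B_{r/2}(z)}|u|\le Cm,\qquad\mu(B_{r/2}(z))\le Crm,\qquad\int_{B_{r/2}(z)}(|\nabla u|^2+u^+)\le Crm^2.$$
\end{lem}
{\sl Proof:} Take $z=0$ and $r=1$. Testing the equation gives $\mu(B_{3/4})\le Cm$. Since $u^-$ is subharmonic, $u\ge-C_0m$ in $B_{3/4}$. We show that $u\le Cm$ in $B_{5/8}$. As $|\Delta u|\le1$, we may assume that $m$ is small.

Let $x\in B_{5/8}$ with $u(x)>0$, and let $B_\rho(x)$ be the largest ball about $x$ in $\{u>0\}$. The bound on $\mu$ makes $\rho$ so small that $B_{4\rho}(x)\subset B_{3/4}$. The non-negative function $w=u+C_0m$ equals $C_0m$ at some $\bar x\in\partial B_\rho(x)$. Green's formula in $B_{4\rho}(x)$ gives $w(\bar x)\ge c\rho^2$, so Harnack's inequality gives $w(x)\le C(w(\bar x)+\rho^2)\le Cm$. The last estimate follows from $u^+dx=u\,d\mu$ and Caccioppoli's inequality. \qed

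\medskip
We use frequency functions of the kind found in \cite{VW,ST}, smoothed as in \cite{DMSV}. Let $\varphi(s)=(1-s^2)_+^3$ and $\psi(s)=-\varphi'(s)/s$. With both evaluated at $s=|x-z|/r$, define the following functions of $(z,r)$:
\begin{equation}\label{defs}
\begin{gathered}
H=\frac1{r^3}\int\psi u^2,\qquad P=\frac1r\int\varphi u^+,\qquad E=\frac1r\int\varphi(|\nabla u|^2-2u^+),\\
I=\frac1{r^3}\int\psi u\,(x-z)\cdot\nabla u,\qquad J=\frac1{r^3}\int\psi\,((x-z)\cdot\nabla u)^2,
\end{gathered}
\end{equation}
\begin{equation}\label{defs2}
h=\sqrt H,\quad N=\frac EH,\quad\nu=\frac IH,\quad V=\frac1{r^3H}\int\psi\,((x-z)\cdot\nabla u-\nu u)^2 .
\end{equation}
The tensor
$$T=(|\nabla u|^2-2u^+)\Id-2\nabla u\otimes\nabla u$$
is divergence free. Testing it with $\varphi\,(x-z)$, and the equation with $\varphi u$, we get
\begin{equation}\label{ident}
I=E+P,\qquad r\partial_rH=2I,\qquad r\partial_rE=2J-4P.
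\end{equation}
Since $V=J/H-\nu^2$, it follows that
\begin{equation}\label{freq}
\nu=N+\frac PH,\qquad r\partial_rN=2V+2(\nu-2)\frac PH .
\end{equation}
It also follows that the Weiss energy $\Phi=r^{-4}(E-2H)$ of \cite{Weiss,MW} satisfies $r\partial_r\Phi=2r^{-4}(J-4I+4H)\ge0$.

\begin{lem}\label{doubling}
Let $u$ be a solution near $\bar B_{r_0}(z)$, with $H(z,r_0)>0$ and $N(z,r_0)\le N_0$, where $N_0\ge2$. Then $0<H(z,r)\le C(N_0)H(z,r/2)$ for all $r\le r_0$.
\end{lem}
{\sl Proof:} By (\ref{freq}), $N$ is non-decreasing where $N\ge2$. So $N\le N_0$ on the interval of radii $r\le r_0$ where $H>0$. Fix such an $r$. Suppose that $H>0$ and $N\ge1$ on $[s,r]\subset[r/2,r]$. There the right hand side of the second identity in (\ref{freq}) is at least $2(\nu-2)(\nu-N)\ge\nu-C$. Hence $\int_s^r\nu\,dt/t\le C$, that is, $H(r)\le CH(s)$.

So either we are done, or there is an $s\in[r/2,r]$ with $H(r)\le CH(s)$ and $N(s)\le1$. In that case Lemma \ref{local} gives
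$$H(s)\le-s^4\Phi(s)\le-s^4\Phi(r/8)\le C\big(H(r/8)+P(r/8)\big)\le CH(r/2).$$
In both cases $H(r/2)>0$, so $H$ never vanishes. \qed

\medskip
In particular we recover the fact, known from \cite{ST}, that a non-trivial solution in a connected open set vanishes on no ball.

\begin{definition}\label{class}
$\cS_\Lambda(R)$ is the class of solutions in $B_R$ such that $0<H(z,r)\le\Lambda H(z,r/2)$ whenever $\bar B_r(z)\subset B_R$.
\end{definition}

Let $u\in\cS_\Lambda(R)$ with $R\ge4$. By a chain of balls, $H(z,r)$ is comparable to $H(0,1)$ for $(z,r)$ in a compact subset of $\{r>0,\ |z|+r<R\}$. By Lemma \ref{local}, $u/h(0,1)$ is then locally bounded in $L^\infty$ and in $W^{1,2}$, uniformly in the class. Moreover $I=\frac12r\partial_rH$ is an integral of $u^2$ against a Lipschitz weight. So $\nu$ is continuous under $L^2$ convergence, and
\begin{equation}\label{nulip}
|\nu(z,r)-\nu(\tilde z,r)|\le C(\Lambda)\frac{|z-\tilde z|}r\quad\text{if }|z-\tilde z|\le r/2\text{ and }B_{4r}(z)\subset B_R.
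\end{equation}

We will quote two results. The first is from \cite[Sections 5 and 6]{MW}, and holds in any dimension.

\begin{pro}\label{MWprop}
At a point $z\in\Sigma(u)$ one of the following holds as $r\to0$.
\begin{enumerate}
\item $\|u_{z,r}\|_{L^2(\partial B_1)}\to\infty$, and every limit of $u_{z,r}/\|u_{z,r}\|_{L^2(\partial B_1)}$ is a homogeneous harmonic polynomial of degree two.
\item $u_{z,r}$ is bounded in $W^{1,2}(B_1)$, and every limit is a non-trivial solution that is homogeneous of degree two.
\item $z$ is degenerate, and $u_{z,r}\to0$ in $W^{1,2}(B_1)$.
\end{enumerate}
The degenerate points form a relatively closed set. The rest of $\Sigma(u)$ has Hausdorff dimension at most $n-2$.
\end{pro}

The second is the discrete Reifenberg theorem of Naber and Valtorta \cite[Theorem 3.4]{NV}. For a measure $\sigma$ let $\beta_\sigma^2(y,t)=\inf_\Pi t^{-4}\int_{B_t(y)}\dist^2(\cdot,\Pi)\,d\sigma$, where $\Pi$ ranges over the affine planes.

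\begin{thm}\label{NVthm}
There are absolute constants $c_R,C_R>0$ with the following property. Let $B_{r_i}(z_i)\subset B_{2s}(x)$ be disjoint balls with centers in $B_s(x)$, and let $\sigma=\sum r_i^2\delta_{z_i}$. If
$$\int_{B}\int_0^\rho\beta_\sigma^2(y,t)\frac{dt}t\,d\sigma(y)\le c_R\rho^2$$
for every ball $B\subset B_{2s}(x)$, where $\rho$ is the radius of $B$, then $\sum r_i^2\le C_Rs^2$.
\end{thm}

Area is not upper semicontinuous under any convergence at our disposal. Our strategy is to prove by compactness a weaker estimate that can be iterated.

\begin{definition}\label{small}
A set $F$ is $(M,\eta)$-small if $F=F_1\cup F_2$ with $\cH^2(F_1)\le M$ and $\cH^2_\infty(F_2)\le\eta$.
\end{definition}

\begin{pro}\label{onestep}
For all $\Lambda$ and $\eta>0$ there is an $M$ such that $\Gamma_u\cap\bar B_1$ is $(M,\eta)$-small for every $u\in\cS_\Lambda(4)$.
\end{pro}

Section 4 reduces this to solutions that are flat in the following sense, and Section 5 treats those.

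\begin{definition}\label{flat}
A function $w$, defined near $\bar B_{r/\delta}(z)$, is $\delta$-flat at $(z,r)$ if there are $\theta>0$ and a unit vector $e$ such that
$$\left\|\frac{w(z+rx)}{\theta r}+|e\cdot x|\right\|_{L^2(B_{1/\delta})}<\delta.$$
We call $\theta$ the amplitude and $z+e^\perp$ the plane of the approximation.
\end{definition}

Notice that flatness is an open condition in $L^2$.

\section{Estimates of the Degenerate Limits.}

In this section constants may depend on $\Lambda$. Let $u_j\in\cS_\Lambda(R_j)$ with $R_j\to R\in[4,\infty]$, and assume that $h_j=h_{u_j}(0,1)\to0$. Put $v_j=u_j/h_j$. Along a subsequence $v_j\to v$ in $L^2_{loc}(B_R)$ and weakly in $W^{1,2}_{loc}$, and in the sense of measures
$$\nabla v_j\otimes\nabla v_j\rightharpoonup\nabla v\otimes\nabla v+\D,\qquad u_j^+/h_j^2\rightharpoonup p.$$
Here $\D$ is the limit of $\nabla(v_j-v)\otimes\nabla(v_j-v)$, so $\D\ge0$. We call $(v,\D,p)$, or simply $v$, a {\sl degenerate limit}. The function $v$ is superharmonic. It is non-positive, because $\{u_j>0\}$ has locally measure $O(h_j)$.

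The quantities (\ref{defs}) and the tensor $T$, divided by $h_j^2$, converge. We denote the limits by the same letters. They satisfy (\ref{ident}), the doubling condition and $\operatorname{div}T=0$. The class of degenerate limits is invariant under the rescalings $v(z+r\cdot)/h(z,r)$. By a diagonal argument it is also compact, with convergence of $v$, $\nabla v\otimes\nabla v+\D$ and $p$.

The next lemma is where three dimensions are essential.

\begin{lem}\label{defect}
Every degenerate limit satisfies $\D\ge2p\,\Id$.
\end{lem}
{\sl Proof:} By rotation it is enough to show that $2\int\zeta\,dp\le\int\zeta\,d\D_{33}$ when $0\le\zeta\in C_c^\infty(B)$ and $B$ is a ball with $\overline{4B}\subset B_R$. Constants may depend on $B$ and $\zeta$.

Let $\rho=\sqrt{h_j}$. Since $|v_j|\le C$ and $|\Delta v_j|\le\rho^{-2}$, we have $|\nabla v_j|\le C/\rho$ in $2B$. Fix a small $\epsilon>0$. Let $O=\{v_j>\epsilon\}\cap B$, and let $O(L)$ be its open $L\rho$-neighbourhood. Let $\{q_i\}$ be a maximal $\rho$-separated subset of $O$. The balls $B_{c\epsilon\rho}(q_i)$ are disjoint and lie in $\{u_j>0\}$. Therefore
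\begin{equation}\label{volO}
|O(L)|\le C(\epsilon,L)\,\mu_j(2B)\to0.
\end{equation}
As $v_j$ is bounded, Green's formula in $3B$ gives $\int_{2B}|x-y|^{-1}d\mu_j(y)\le C\rho^2$ for $x\in2B$. By the maximum principle this holds for all $x\in\R^3$. Hence
\begin{equation}\label{dini}
\sum_i\frac\rho{\rho+|x-q_i|}\le C(\epsilon)\qquad\text{for all }x\in\R^3.
\end{equation}

{\bf Claim:} {\sl For every $L\ge1$ there are an $L'>L$, independent of $j$, and $3$-Lipschitz functions $g_1,g_2$ on $\R^3$ such that $|g_a|\le L'\rho$, and $\nabla g_a=e_a$ in $O(L)$.}

{\sl Proof of the claim:} The construction is a variant of the width functions of Alberti, Cs\"ornyei and Preiss \cite{ACP}. Take $\rho$ as the unit of length, and let $n_x(s)$ be the number of $q_i$ in $B_s(x)$. Then (\ref{dini}) says that $\int_0^\infty n_x(s)(1+s)^{-2}ds\le C(\epsilon)$. So if $L'$ is large, every $x$ has a radius $s=s(x)\in[L+1,L']$ with $2(L+1)n_x(2s)\le s/2$.

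Since $O(L)\subset\bigcup B_{L+1}(q_i)$, the radii $t<s$ for which $\partial B_t(x)$ meets $O(L)$ have measure at most $s/2$. Every curve from $x$ to $\partial B_s(x)$ therefore has length at least $s/2$ outside $O(L)$.

Let $l(x,y)$ be the infimum of the length outside $O(L)$ of rectifiable curves from $x$ to $y$. Cutting such a curve at successive exit points from the balls just chosen gives $2l(x,y)\ge|x-y|-L'$. The function
$$f_a(x)=\inf_y\big(y_a+2l(x,y)\big)$$
is thus $2$-Lipschitz, is locally constant in $O(L)$, and satisfies $x_a-L'\le f_a\le x_a$. The claim follows with $g_a=x_a-f_a$.

\smallskip
Put $L_0=1$ and $L_{i+1}=2L_i'$, and fix an integer $k$. For each $j$ there is an $i<k$ such that the integral of $|\nabla v_j|^2+u_j^+/h_j^2$ over $B\cap O(L_{i+1})\setminus O(L_i)$ is at most $C/k$. Let $\xi$ be a cut-off function equal to $1$ in $O(L_i)$ and to $0$ outside $O(L_{i+1})$, with $|\nabla\xi|\le1/(L_i'\rho)$. Take $g_1,g_2$ for $L=L_i$, and test $\operatorname{div}T=0$ for $u_j$ with $\zeta\xi\,(g_1,g_2,0)$.

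The term with $\nabla\zeta$ is $o(h_j^2)$. In $O(L_i)$ the rest of the integrand is $\zeta(T_{11}+T_{22})=\zeta\,(2(\partial_3u_j)^2-4u_j^+)$. Also $\int_{B\setminus O}u_j^+\le\epsilon h_j\mu_j(B)\le C\epsilon h_j^2$. Thus
$$2\int\zeta\frac{u_j^+}{h_j^2}\le\int_{O(L_k)}\zeta(\partial_3v_j)^2+\frac Ck+C\epsilon+o(1).$$
By (\ref{volO}) we may replace $v_j$ by $v_j-v$ on the right. Let $j\to\infty$, then $k\to\infty$ and $\epsilon\to0$. \qed

\medskip
For a degenerate limit put $\D_*=\D-2p\,\Id\ge0$, $N_*=(E-4P)/H$ and
$$V_*=\frac1{r^3H}\left(\int\psi\,((x-z)\cdot\nabla v-\nu v)^2+\int\psi\,(x-z)\cdot d\D_*(x-z)\right).$$

\begin{lem}\label{mono}
We have $0\le N_*\le\nu=N_*+5P/H$ and
\begin{equation}\label{monoeq}
r\partial_rN_*=2V_*+2\nu(\nu-N_*)\ge0.
\end{equation}
The limit $\lambda(z)=N_*(z,0+)$ equals $\lim_{r\to0}\log h(z,r)/\log r$.
\end{lem}
{\sl Proof:} First, $E-4P=r^{-1}\int\varphi\,(|\nabla v|^2dx+d\operatorname{tr}\D_*)\ge0$. Next, $r\partial_rP=-P+r^{-3}\int\psi|x-z|^2dp$. So by (\ref{ident})
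$$r\partial_r(E-4P)=2J-\frac4{r^3}\int\psi|x-z|^2dp=2H(V_*+\nu^2),$$
which gives (\ref{monoeq}). In particular $(\nu-N_*)^2$ is integrable at $0$ with respect to $dr/r$. Since $r\partial_r\log h=\nu$, the last statement follows from the Cauchy--Schwarz inequality. \qed

\medskip
The function $\lambda$ is upper semicontinuous, so $K=\{\lambda\ge1\}$ is relatively closed. Almost all of the free boundary accumulates on $K$.

\begin{lem}\label{nearK}
If $U$ is an open set containing $K\cap\bar B_1$, then $\cH^2_\infty(\Gamma_{u_j}\cap\bar B_1\setminus U)\to0$.
\end{lem}
{\sl Proof:} Fix $L$. Let $F_j$ be the set of $x\in\Gamma_{u_j}\cap\bar B_1$ with $\mu_j(B_s(x))\le Lh_js^2$ for all $s\le1$. By Vitali's lemma, the rest of $\Gamma_{u_j}\cap\bar B_1$ has $\cH^2_\infty$ at most $C/L$. For $x\in F_j$ and $r\le1$, the mean of $-v_j$ over $\partial B_r(x)$ is
$$\frac1{4\pi h_j}\int_0^r\frac{\mu_j(B_s(x))}{s^2}\,ds\le Lr.$$
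If $z$ is a limit of such points, the mean of the subharmonic function $|v|$ over $B_r(z)$ is at most $Lr$. So $h(z,r)\le CLr$ for small $r$, and $z\in K$. Hence $F_j\subset U$ for large $j$. \qed

\begin{lem}\label{split}
For $\delta,\tau>0$ there is a $\gamma>0$ with the following property. Let $v$ be a degenerate limit in $B_{2/\gamma}$, and let $F\subset K\cap\bar B_1$ satisfy $N_*(z,1/\gamma)-\lambda(z)\le\gamma$ for all $z\in F$. Then either $F$ lies within distance $\tau$ of a line, or $v$ is $\delta$-flat at $(z,1)$ for every $z\in F$.
\end{lem}
{\sl Proof:} Otherwise we let $\gamma\to0$ and find a degenerate limit $v$ in $\R^3$ and non-collinear points $z_0,z_1,z_2$ such that $N_*(z_i,\cdot)\equiv\lambda_i\ge1$, while $v$ is not $\delta$-flat at $(z_0,1)$. Lemma \ref{mono} gives
$$p=0,\qquad(x-z_i)\cdot\nabla v=\lambda_iv,\qquad\D(x-z_i)=0.$$
The $\lambda_i$ are equal, by the growth of $v$ at infinity. Choose coordinates in which the $z_i$ lie in $\{x_3=0\}$. Then $v$ is a homogeneous function of $x_3$. The only entry of $\D$ that may be non-zero is $\D_{33}$, and it is supported in $\{x_3=0\}$. The third component of $\operatorname{div}T=0$ reads $\partial_3((\partial_3v)^2+\D_{33})=0$. So $\D=0$ and $|\partial_3v|$ is constant. Thus $v=-\theta|x_3|$ with $\theta>0$, a contradiction. \qed

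\begin{lem}\label{aeflat}
For $\cH^2$-a.e. $z\in K\cap\bar B_1$ and every $\delta>0$, there are arbitrarily small $r$ such that $v$ is $\delta$-flat at $(z,r)$. At such points $\lambda(z)=1$.
\end{lem}
{\sl Proof:} Fix $\delta$ and a small absolute $\tau$, and take $\gamma$ from Lemma \ref{split}. Let $F_m$ be the set of $z\in K\cap\bar B_1$ such that $N_*(z,1/m)-\lambda(z)\le\gamma$ and $v$ is not $\delta$-flat at $(z,r)$ for any $r\le1/m$. If $z\in F_m$ and $r\le\gamma/m$, then $F_m\cap\bar B_r(z)$ lies within $\tau r$ of a line. It is therefore covered by $C/\tau$ balls of radius $4\tau r$ centered in $F_m$. For $16C\tau<1$, iteration gives $\cH^2(F_m)=0$. This proves the first statement. At such points $\nu(z,r)\to1$ along a sequence $r\to0$, and $\lambda(z)\le\nu(z,r)$. \qed

\medskip
The following packing estimate is obtained by the scheme of \cite{NV,DMSV}.

\begin{lem}\label{packing}
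$K\cap\bar B_1$ is the union of sets $K_m$, $m\ge1$, with the following property. Any disjoint balls with centers in $K_m$ and radii $r_i\le1$ satisfy $\sum r_i^2\le C_m<\infty$.
\end{lem}
{\sl Proof:} We first show that for $y\in K\cap\bar B_1$ and $t\le1/4$ there is a plane $\Pi$ with
\begin{equation}\label{beta}
\dist^2(z,\Pi)\le Ct^2V_*(z,4t)\qquad\text{for all }z\in B_t(y).
\end{equation}
Rescale so that $y=0$, $t=1$ and $h(0,1)=1$. Then $\|\nabla v-qv\|_{L^2(B_1)}\ge c$ for every $q\in\R^3$. Indeed, otherwise compactness gives a limit that is a non-zero multiple of $e^{q\cdot x}$ in $B_1$, whereas $\nu(0,\cdot)\ge1$ implies $h(0,s)\le s$ for $s\le1$. Hence there is an $f$ of norm one in $L^2(B_1)$ with $\int fv=0$ and $|\int f\nabla v|\ge c$. Now
$$z\mapsto\int f\,\big((x-z)\cdot\nabla v-\nu(z,4)v\big)$$
is an affine function whose gradient has length at least $c$. It is bounded by $CV_*(z,4)^{1/2}$, which proves (\ref{beta}).

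Let $K_m=\{z\in K\cap\bar B_1:N_*(z,1/m)-\lambda(z)\le\gamma_0\}$, with $\gamma_0$ small. Balls of radius larger than $s_m=1/(100m)$ are controlled by their volume. So consider finitely many disjoint balls $B_{r_i}(z_i)$ with $z_i\in K_m$ and $r_i\le s_m$, and put $\sigma_s=\sum_{r_i\le s}r_i^2\delta_{z_i}$. It is enough to show that $\sigma_s(B_s(x))\le C_Rs^2$ for all $x$ and all $s\le s_m$.

This is trivial for small $s$. Assume it for radii up to $s/2$. By covering and disjointness, $\sigma_t(B_{4t}(y))\le C't^2$ for all $y$ and all $t\le s$, with $C'$ absolute. Let $\sigma$ be the restriction of $\sigma_s$ to $B_s(x)$. If $\beta_\sigma(z_i,t)\ne0$, then disjointness shows that all atoms in $B_t(z_i)$ have $r_j\le t$. So by (\ref{beta}), Fubini's theorem and (\ref{monoeq}), any ball $B$ of radius $\rho\le2s$ satisfies
$$\int_B\int_0^\rho\beta_\sigma^2\,\frac{dt}t\,d\sigma\le C\int_{2B}\int_0^\rho V_*(z,4t)\frac{dt}t\,d\sigma_{\min(\rho,s)}(z)\le C\gamma_0\rho^2.$$
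For small $\gamma_0$, Theorem \ref{NVthm} closes the induction. \qed

\medskip
We return to solutions and prove two cases of Proposition \ref{onestep}.

\begin{pro}\label{nondeg}
For $\eta,\epsilon>0$ there is an $M$ such that $\Gamma_u\cap\bar B_1$ is $(M,\eta)$-small whenever $u\in\cS_\Lambda(4)$ and $h(0,1)\ge\epsilon$.
\end{pro}
{\sl Proof:} We first check that $\cH^2(\Sigma(w))=0$ for any non-trivial solution $w$ in a ball. By Proposition \ref{MWprop} we need only consider the set $\Sigma_0$ of degenerate points. There $\Phi(z,0+)=0$, so $\nu(z,r)\ge N(z,r)\ge2$ for all $r$. If $\cH^2(\Sigma_0)>0$, the density theorem for $\cH^2_\infty$ gives $z\in\Sigma_0$ and $r_j\to0$ with $\cH^2_\infty(\Sigma_0\cap\bar B_{r_j}(z))\ge cr_j^2$. By Lemma \ref{doubling}, the functions $w_{z,r_j}$ lie in a fixed class $\cS_{\Lambda'}(4)$, so they generate a degenerate limit. A Hausdorff limit of the rescaled sets has positive $\cH^2_\infty$, and $\lambda\ge2$ on it. This contradicts Lemma \ref{aeflat}.

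Now suppose that $u_j$ satisfies the hypotheses and that $\Gamma_{u_j}\cap\bar B_1$ is not $(j,\eta)$-small. A subsequence of $u_j/h_{u_j}(0,1)$ converges in $C^1_{loc}$, and weakly in $W^{2,2}_{loc}$, to some $w\not\equiv0$. Since $\Delta w=0$ a.e. on $\{w=0\}$, we have $\Delta w=-\kappa\chi_{\{w>0\}}$ for some $\kappa\in[0,1/\epsilon]$. So $w$ is harmonic or a multiple of a solution. In both cases $\Sigma(w)\cap\bar B_1$ has an open neighbourhood $U$ with $\cH^2_\infty(U)\le\eta$. For large $j$, the implicit function theorem puts $\Gamma_{u_j}\cap\bar B_1\setminus U$ in a fixed number of uniformly Lipschitz graphs. This is a contradiction. \qed

\begin{pro}\label{loss}
For $\delta,\eta>0$ there is a $\gamma>0$, and for every $L$ there is then an $M$, with the following property. Let $1/\gamma\le\rho\le L$, $u\in\cS_\Lambda(4\rho)$ and $\nu(0,\rho)\le1+\gamma$. If $u$ is not $\delta$-flat at $(z,1)$ for any $z\in\bar B_1$, then $\Gamma_u\cap\bar B_1$ is $(M,\eta)$-small.
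\end{pro}
{\sl Proof:} Choose $\tau$ so that the part of $\bar B_1$ within $2\tau$ of any line has $\cH^2_\infty$ at most $\eta/2$. Take $\gamma$ much smaller than the constant in Lemma \ref{split}. Suppose that for some $L$ there are counterexamples $u_j$ with $M=j$ and $\rho_j\to\rho$. By Proposition \ref{nondeg} they generate a degenerate limit $v$, which is not $\delta$-flat at $(z,1)$ for any $z\in\bar B_1$. For $z\in K\cap\bar B_1$, (\ref{nulip}) gives
$$1\le\lambda(z)\le N_*(z,\rho)\le\nu(z,\rho)\le1+C\gamma.$$
So $K\cap\bar B_1$ lies within $\tau$ of a line. By Lemma \ref{nearK}, $\cH^2_\infty(\Gamma_{u_j}\cap\bar B_1)\le\eta$ for large $j$, a contradiction. \qed

\section{Estimates Close to a Flat Layer.}

The goal of this section is the following estimate.

\begin{pro}\label{flatprop}
For all $\Lambda$ and $\eta>0$ there are $\delta_0>0$ and $M$ with the following property. If $u\in\cS_\Lambda(2/\delta_0)$ is $\delta_0$-flat at $(0,1)$, then $\Gamma_u\cap\bar B_1$ is $(M,\eta)$-small.
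\end{pro}

A solution may stay flat for arbitrarily many scales, so we must work with (\ref{freq}) rather than with Lemma \ref{mono}.

The parameters are chosen in the following order. First come absolute constants $\tau$, $\alpha$ (small) and $k$ (large). Then come a flatness threshold $\delta$, a small dyadic number $\ell_0$, and finally $\delta_0$. We write $\omega$ for any quantity whose absolute value is bounded by a function of $\delta$ that tends to zero with $\delta$. This function may depend on constants fixed before $\delta$, but not on $u$, $\ell_0$ or $\delta_0$.

\begin{lem}\label{flatfacts}
Let $u$ be a solution that is $\delta$-flat at $(0,1)$, with amplitude $\theta$ and normal $e$. Put $w=u/\theta$ and $c_H=\int\psi(|x|)x_3^2\,dx$.
\begin{enumerate}
\item We have $\theta\le\omega$ and, for each fixed $R$,
$$\int_{B_R}\Big(\big|\nabla(w+|e\cdot x|)\big|^2+u^+/\theta^2\Big)\le\omega.$$
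At $(0,1)$ we have $N=1+\omega$, $\nu=1+\omega$, $V+P/H\le\omega$ and $H=(c_H+\omega)\theta^2$.
\item Let $|x|=1$, $|e\cdot x|\ge9/10$, $W=B_{1/10}(x)$ and $m=\mu(2W)/\theta$. Then $|w|\le C$ in $W$ and $m\le\omega$. The set $W\cap\{w\ge-3/5\}$ is covered by balls with $\sum r_i^2\le Cm$.
\end{enumerate}
\end{lem}
{\sl Proof:} Consider a sequence with $\delta\to0$ and, after rotation, fixed $e$. Then $w\to-|e\cdot x|$ in $L^2_{loc}$. The limit is not $C^1$ and $|\Delta w|\le1/\theta$, so $\theta\to0$. The measures $\mu/\theta$ converge to twice the area on $e^\perp$. By Lemma \ref{local}, locally $|w|\le C|e\cdot x|+o(1)$. Hence $u^+\theta^{-2}dx=w\,d\mu/\theta\to0$. For $\zeta\in C_c^\infty$ we get
$$\int\zeta|\nabla w|^2=\int\zeta\frac{u^+}{\theta^2}+\frac12\int w^2\Delta\zeta\to\int\zeta.$$
So the gradients converge strongly, and (1) follows.

The first two claims of (2) have just been shown. Let $\tilde\mu$ be the restriction of $\mu/\theta$ to $2W$, and let
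$$U(y)=\frac1{4\pi}\int_0^\infty\frac{\tilde\mu(B_s(y))}{s^2}\,ds$$
be its Newtonian potential. Then $w-U$ is harmonic in $2W$ and $U\to0$ in $L^1(2W)$. So $w-U\to-|e\cdot y|\le-4/5$ uniformly in $W$. Hence $U(y)\ge1/10$ at any $y\in W$ with $w(y)\ge-3/5$. As $m$ is small, this forces $\tilde\mu(B_s(y))\ge s^2$ for some $s\le1$. Vitali's lemma finishes the proof. \qed

\medskip
{\bf The approximating graph.} Let $u$ be as in Proposition \ref{flatprop}, with $e=e_3$. We make a stopping time construction in the manner of David and Semmes \cite{DS}.

Let $Q\subset Q_0=[-8,8)^2$ be a dyadic square with side $\ell_Q\le1$ and center $c_Q$. Say that an affine function $a$ on $\R^2$ {\sl fits} $Q$ if $|\nabla a|\le\alpha$ and $u$ is $\delta$-flat at $((c_Q,a(c_Q)),\ell_Q)$, with the graph of $a$ as its plane. If $\delta_0$ is small, $a_Q=0$ fits every $Q$ with $\ell_Q\ge\ell_0$. We put these squares in a family $\cT$.

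Inductively, we put a child $Q'$ of $Q\in\cT$ in $\cT$ if it is fitted by some $a_{Q'}$ with $|a_{Q'}(c_{Q'})-a_Q(c_{Q'})|\le\ell_Q$, and we fix one such function. Otherwise $Q'$ is a {\sl stopping square}.

Two flat approximations whose scales are comparable, and whose centers are within a bounded multiple of the scale, describe $u$ on a common ball. So their amplitudes have ratio $1+\omega$, and their planes are $\omega$-close at that scale. This applies to a square and its child. It also applies to nearby squares of one generation, because by induction their parents' planes are close. Hence
\begin{equation}\label{close}
|a_Q(y)-a_{Q'}(y)|\le\omega\,(\ell_Q+|y-c_Q|)
\end{equation}
for $Q,Q'\in\cT$, whenever $\ell_Q/\ell_{Q'}$, $\ell_{Q'}/\ell_Q$ and $\dist(Q,Q')/\ell_Q$ are bounded by a fixed constant.

A child has at least $3/4$ of the amplitude of its parent. On the other hand, the amplitude of $Q$ is at most $\ell_Q$ by Lemma \ref{flatfacts}(1), rescaled. So $\cT$ is finite and the stopping squares partition $Q_0$.

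On $Q_0$ define the positive, $\frac1{10}$-Lipschitz function
$$d(y)=\tfrac1{10}\min_{Q\in\cT}\big(\ell_Q+\dist(y,Q)\big).$$
For $d(y)\le r\le1$ choose $Q(y,r)\in\cT$ with side in $[r/2,10r]$ and within $10r$ of $y$. The minimizing square or one of its ancestors will do. Take a Whitney partition of unity $\phi_i$ on $Q_0$, subordinate to discs $B'_{2d(y_i)}(y_i)$ of bounded overlap, and put
$$A=\sum_i\phi_i\,a_{Q(y_i,d(y_i))},\qquad z_y=(y,A(y)).$$
We apply (\ref{close}) to neighbours, and sum it along chains of ancestors, where the errors form a geometric series. This gives
\begin{equation}\label{graph}
|A|\le\omega,\quad|\nabla A|\le2\alpha,\quad|D^2A|\le\frac\omega d,\quad|A-a_{Q(y,r)}|\le\omega r\ \text{ in }B'_{Cr}(y)\cap Q_0,
\end{equation}
for any fixed $C$. Consequently $u$ is $\omega$-flat at $(z_y,r)$ for all $y\in Q_0$ and $d(y)\le r\le4$, with a plane of slope at most $\alpha$. For $r\ge1$ this comes directly from the $\delta_0$-flatness. As amplitude we may take
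$$\theta(y,r)=r^{-1}\big(H(z_y,r)/c_H\big)^{1/2}.$$
This function changes by a factor $1+\omega$ when $r$ changes by a bounded factor and $y$ by a bounded multiple of $r$. By iteration,
\begin{equation}\label{slow}
\theta(y,r)\ge\tfrac12(s/r)^{1/4}\theta(y,s)\qquad\text{for }d(y)\le s\le r\le4.
\end{equation}

Next put
$$t(x)=|x_3-A(x')|,\qquad\Omega=\{x:\ x'\in B_7',\ d(x')\le t(x)\le2\},$$
and for $x\in\Omega$ put
$$\theta(x)=\theta(x',t(x)),\qquad b=\tfrac12\theta t,\qquad W_x=B_{t(x)/10}(x).$$
Differentiating $H$ gives $|\nabla\theta|\le C\theta/t$. Let $G=\{x\in\Omega:u>-b\}$. Lemma \ref{flatfacts}(2), applied at $(z_{x'},t(x))$, gives the following, with $\theta$ and $t$ evaluated at $x$ and $C_1$ absolute:
\begin{equation}\label{whit}
\begin{gathered}
|u(x)|\le C_1\theta t,\qquad\mu(2W_x)\le\omega\theta t^2,\\
\cH^2_\infty(G\cap W_x)\le C\frac{\mu(2W_x)}\theta,\qquad|G\cap W_x|\le C\Big(\frac{\mu(2W_x)}\theta\Big)^{3/2}\le\omega t\,\frac{\mu(2W_x)}\theta.
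\end{gathered}
\end{equation}
We will sum these estimates over coverings by balls $W_x$ whose doubles have bounded overlap. Notice that $2W_x\subset\Omega$ if $x'\in B_6'$ and $2d\le t\le3/2$.

Fix $\zeta_0\in C_c^\infty(B_5')$ with $0\le\zeta_0\le1$ and $\zeta_0=1$ in $B_4'$. Let $\zeta=\zeta_0^2$ and $\cR=\{(y,r):y\in Q_0,\ d(y)\le r\le1\}$. The main estimate of this section is the following.

\begin{lem}\label{average}
We have
$$\mathcal V:=\iint_\cR\zeta(y)V(z_y,r)\,dy\frac{dr}r\le\omega,\qquad\cM:=\int_\Omega\frac{\zeta(x')}{\theta(x)}\,d\mu\le\omega.$$
\end{lem}
{\sl Proof:} Both quantities are finite because $\inf d>0$. Define $\mathcal P$ like $\mathcal V$, with $P/H$ in place of $V$. On $\cR$ we have $N=1+\omega$ and $\nu=1+\omega$. Integrating (\ref{freq}) therefore gives
\begin{equation}\label{VP}
\mathcal V\le(1+\omega)\mathcal P+\omega.
\end{equation}
Write $V$ and $P/H$ as integrals in $x$. We may replace $\zeta(y)$ by $\zeta(x')$ in them, at a cost of $C\iint_\cR(V+P/H)\,dy\,dr\le\omega$. We then integrate in $(y,r)$ first.

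For a flat graph the resulting kernels are explicit. With $X=(y,t)$, $y\in\R^2$, $r>0$ and $c_0=2\pi c_H^{-1}\int_0^1\varphi s^2ds$,
\begin{equation}\label{kernel}
\iint\frac{\varphi(|X|/r)}{c_Hr^4}\,dy\,dr=\frac{c_0}t,\qquad\iint\frac{\psi(|X|/r)}{c_Hr^6}\,X\otimes X\,dy\,dr=\frac{c_0}t\,\Id.
\end{equation}
Indeed $\int|X|^{-3}dy=2\pi/t$, $\int|X|^{-5}X\otimes X\,dy=\frac{2\pi}{3t}\Id$ and $\int\psi s^4ds=3\int\varphi s^2ds$. The proof rests on the equality of the two constants in (\ref{kernel}).

{\sl The upper bound.} Put
$$\mathcal U=\int_\Omega\frac{\zeta u^+}{\theta^2t}\,dx,$$
so that $\mathcal U\le C_1\cM$ by (\ref{whit}). The kernel multiplying $\zeta u^+(x)$ in $\mathcal P$ is
$$\iint_\cR\frac{\varphi(|x-z_y|/r)}{c_H\theta(y,r)^2r^4}\,dy\,dr.$$
Let $x\in\Omega$. By (\ref{slow}), the radii $r>kt$ contribute at most $Ck^{-1/2}/(\theta^2t)$. For $r\le kt$, on the support of the integrand we have $\theta(y,r)=(1+\omega)\theta(x)$ and
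$$x-z_y=(x'-y,\pm t)+O(\alpha|x'-y|).$$
So the kernel is at most $(1+\tau)c_0/(\theta^2t)$, if $\alpha$ and $1/k$ are small in terms of $\tau$.

The kernel vanishes for $t>2$. For $t<d(x')$ only radii $r\ge d(x')/2$ occur, and the kernel is at most $C/(\theta(x',d)^2d)$. By Lemma \ref{flatfacts}(1), these points contribute at most $\omega\sum_id(y_i)^2\le\omega$. With (\ref{VP}) we obtain
\begin{equation}\label{upper}
\mathcal V\le(1+2\tau)c_0\,\mathcal U+\omega.
\end{equation}

{\sl The lower bound.} Let $G'=G\cap\{x'\in B_5',\ 2d\le t\le1/k\}$. By (\ref{whit}),
\begin{equation}\label{err}
\mathcal E:=\int_{G'}\frac{\zeta+t^2}t\,dx\le\omega\int_\Omega\frac{\zeta+t^2}\theta\,d\mu\le\omega(\cM+1).
\end{equation}
If $x\in G'$, every $(y,r)$ with $|x-z_y|<r\le kt$ lies in $\cR$, because $d(y)\le t/2+|y-x'|/10\le|x-z_y|$. In $\mathcal V$ we keep only these $x$ and $(y,r)$. We use
$$((x-z_y)\cdot\nabla u-\nu u)^2\ge(1-\tau)((x-z_y)\cdot\nabla u)^2-C_\tau\theta^2t^2$$
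and the second identity in (\ref{kernel}), with the same approximations as above. The result is
\begin{equation}\label{lower}
\mathcal V\ge(1-2\tau)c_0\int_{G'}\frac{\zeta|\nabla u|^2}{\theta^2t}\,dx-C_\tau\mathcal E-\omega.
\end{equation}

{\sl The equation.} Let $0\le\xi\le1$ be smooth, with $\xi=0$ on $[0,2]$ and $\xi=1$ on $[3,\infty)$. Put
$$\Xi=\zeta_0\,\xi(t/d)\,\xi(1/(kt)),\qquad g=\frac{\Xi^2}{\theta^2t}.$$
Then $|\nabla\Xi|\le C(\zeta_0+t)/t$ and $|\nabla b|\le C\theta$, and $0<u+b\le C\theta t$ in $G$. Testing the equation with $g\,(u+b)^+$ gives
\begin{align*}
\int g\,(u+b)\,d\mu&\le\int_{G'}g|\nabla u|^2+C\int_{G'}\frac{\Xi\,(\zeta_0+t)}{\theta t}|\nabla u|\\
&\le(1+\tau)\int_{G'}\frac{\zeta|\nabla u|^2}{\theta^2t}+C_\tau\mathcal E.
\end{align*}
In $\Omega$ we have $\Xi=\zeta_0$ outside the layers $t\le3d$ and $t\ge1/(3k)$. The integral of $dx/t$ over these layers is bounded, so by (\ref{whit}) the integral of $d\mu/\theta$ over them is at most $\omega$. The left hand side above is therefore at least $\mathcal U+\cM/2-\omega$.

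Combining this with (\ref{upper}), (\ref{err}) and (\ref{lower}) yields
$$(1-3\tau)(\mathcal U+\cM/2)\le(1+2\tau)\mathcal U+\omega(\cM+1).$$
We fix $\tau$ so that $5\tau C_1+3\tau/2\le1/4$. Since $\mathcal U\le C_1\cM$, we get $\cM\le\omega$. Then $\mathcal V\le\omega$ by (\ref{upper}). \qed

\begin{lem}\label{tilt}
We have
$$\int_{B_2'}|\nabla A|^2dy\le\omega,\qquad\int_{B_2'}\int_{12d(y)}^{2/5}(\nu(z_y,r)-1)^2\,\frac{dr}r\,dy\le\omega.$$
\end{lem}
{\sl Proof:} For $y_0\in B_3'$ and $2d(y_0)\le r\le1/10$, put $W=W_{z_{y_0}+re_3}$ and
$$\epsilon(y_0,r)^2=\frac1{r^2}\int_{B_r'(y_0)}V(z_y,4r)\,dy,\qquad m(y_0,r)=\frac{\mu(W)}{\theta(y_0,r)r^2}\le\omega.$$
By Lemma \ref{average} and Fubini's theorem,
\begin{equation}\label{carleson}
\iint(\epsilon^2+m)\,dy_0\frac{dr}r\le\omega.
\end{equation}

{\bf Claim:} {\sl There is an affine function $l$ such that}
$$\frac1{r^4}\int_{B_r'(y_0)}|A-l|^2\le C\epsilon^2,\qquad\frac1{r^2}\int_{B_r'(y_0)}(\nu(z_y,4r)-1)^2dy\le C(\epsilon^2+m).$$

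{\sl Proof of the claim:} Rescale so that $z_{y_0}=0$ and $r=1$, and let $w$ be $u$ divided by its amplitude. Then $w$ is $\omega$-close in $W^{1,2}(W)$ to $-e\cdot x$, for a unit vector $e=e_3+O(\alpha)$. For $y\in B_1'$ put $\nu_y=\nu(z_y,4)$ and
$$Z_y=(x-z_y)\cdot\nabla-\nu_y,\qquad\text{so that}\qquad\|Z_yw\|_{L^2(W)}^2\le CV(z_y,4).$$
The functions $1$ and $e\cdot x$ are linearly independent on $W$. So there is an $f$ with $\|f\|_{L^2(W)}\le C$, $\int f=1$ and $\int fw=0$. Then $\int fZ_yw$ is a constant minus $z_y\cdot\int f\nabla w$, and $\int f\nabla w=-e+\omega$. This proves the first inequality.

Given $y$, choose $y^1,y^2\in B_1'$ such that $V(z_{y^i},4)\le C\epsilon^2$ and the triangle $y,y^1,y^2$ has area at least $c$. Put $\epsilon_y^2=\epsilon^2+V(z_y,4)$ and $q_i=z_{y^i}-z_y$. The commutator identity
$$Z_yZ_{y^i}-Z_{y^i}Z_y=q_i\cdot\nabla$$
shows that $\|q_i\cdot\nabla w\|_{W^{-1,2}(W)}\le C\epsilon_y$. Let $\mathbf n$ be a unit normal to $q_1$ and $q_2$. Since $\|\Delta w\|_{W^{-2,2}(W)}\le Cm$, all second derivatives of $w$, including $\partial_{\mathbf n}^2w$, have norm at most $C(\epsilon_y+m)$ in $W^{-2,2}(W)$. Now
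$$(1-\nu_y)\nabla w=\nabla(Z_yw)-D^2w\,(x-z_y),$$
and $\nabla w$ is close to $-e$. Hence $|\nu_y-1|\le C(\epsilon_y+m)$, and the claim follows.

\smallskip
The second estimate of the lemma follows from the claim, (\ref{carleson}) and Fubini's theorem.

The first is the easy $L^2$ case of Dorronsoro's theorem \cite{Dor}, and we include the argument. Let $\varrho\in C_c^\infty(B_1')$ be radial and non-zero, with mean zero, and let $\varrho_r=r^{-2}\varrho(\cdot/r)$. Convolution with $\varrho_r$ annihilates affine functions. Let $\zeta_1\in C_c^\infty(B_3')$ equal $1$ in $B_2'$. By Plancherel's theorem,
$$\int|\nabla(\zeta_1A)|^2=c\int_0^\infty\!\!\int|\varrho_r*(\zeta_1A)|^2\,dy\,\frac{dr}{r^3}.$$
The radii $r\ge1/10$ contribute $\omega$, since $|A|\le\omega$. For smaller $r$, (\ref{graph}) gives
$$|\varrho_r*(\zeta_1A)-\zeta_1\,\varrho_r*A|\le C\min(r^2,\omega).$$
Finally, $|\varrho_r*A(y)|$ is at most $Cr\epsilon(y,r)$ if $r\ge2d(y)$, and at most $\omega r^2/d(y)$ if $r\le2d(y)$. Each of these terms contributes $\omega$. \qed

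\medskip
{\sl Proof of Proposition \ref{flatprop}:} The part of $\Gamma_u\cap\bar B_1$ where $t\ge2d$ lies in $G$. By (\ref{whit}) and Lemma \ref{average}, its $\cH^2_\infty$ is at most $C\cM\le\omega$.

On a stopping square $Q$ we have $d\le\ell_Q/5$. So the rest of $\Gamma_u\cap\bar B_1$ is covered by the balls $B_Q=\bar B_{2\ell_Q}(z_{c_Q})$, where $Q$ ranges over the stopping squares that meet $\bar B_1'$. These squares are disjoint, lie in $B_2'$ and have $\ell_Q\le\ell_0$. We divide them into three classes.

The first class consists of the squares whose parent $\hat Q$ has $|\nabla a_{\hat Q}|\ge\alpha/2$. By (\ref{close}), (\ref{graph}) and the divergence theorem, the mean of $\nabla A$ over $Q$ is $\nabla a_{\hat Q}+\omega$. So Lemma \ref{tilt} gives $\sum\ell_Q^2\le\omega$ for this class. We now fix $\delta$ so small that the sets found so far have total $\cH^2_\infty$ at most $\eta/3$.

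If $Q$ is not in the first class, then $u$ is not $\frac\delta{10}$-flat at $(z,2\ell_Q)$ for any $z\in B_Q$. Indeed, the plane of such an approximation would be $\omega$-close to the plane of $\hat Q$. It would then fit $Q$, and $Q$ would belong to $\cT$.

Let $\gamma$ be given by Proposition \ref{loss} for $\delta/10$ and $\eta/200$. Let $L$ be large, and take $\ell_0\le1/(5L)$. The second class consists of the remaining squares for which
$$\nu(z_{c_Q},2\ell_Q\rho)>1+\gamma\qquad\text{for all }\rho\in[1/\gamma,L].$$
For such a square, (\ref{nulip}) gives $\nu(z_y,r)\ge1+\gamma/2$ when $y\in Q$ and $C\ell_Q/\gamma\le r\le2L\ell_Q$. By Lemma \ref{tilt},
$$\gamma^2\log(2L\gamma/C)\sum\ell_Q^2\le C$$
for this class. We fix $L$ so large that these balls $B_Q$ have total $\cH^2_\infty$ at most $\eta/3$. This determines $\ell_0$, and then $\delta_0$.

For every other square, Proposition \ref{loss} applies to $u_{z_{c_Q},2\ell_Q}$. So $\Gamma_u\cap B_Q$ is $(4M\ell_Q^2,\eta\ell_Q^2/50)$-small. Since $\sum\ell_Q^2\le4\pi$, the proposition follows. \qed

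\section{Proof of The Main Theorem.}

{\sl Proof of Proposition \ref{onestep}:} Suppose that $u_j\in\cS_\Lambda(4)$ and that $\Gamma_{u_j}\cap\bar B_1$ is not $(j,\eta)$-small. By Proposition \ref{nondeg}, a subsequence generates a degenerate limit $v$. Cover the exceptional null set of Lemma \ref{aeflat} by open balls with $\sum r_i^2\le\eta/3$.

Let $K_m$ and $C_m$ be as in Lemma \ref{packing}. Let $\delta_m$ and $M_m$ be given by Proposition \ref{flatprop} for $\eta_m=2^{-m}\eta/(75C_m)$. Each non-exceptional $z\in K_m$ has a radius $r\le\delta_m$ such that $v$ is $\delta_m$-flat at $(z,r)$. By Vitali's lemma, these points are covered by such balls $B_r(z)$ for which the balls $B_{r/5}(z)$ are disjoint. For each $m$, the selected balls have $\sum r^2\le25C_m$.

Finitely many of all the balls chosen cover the compact set $K\cap\bar B_1$. For large $j$, the function $u_j$ is $\delta_m$-flat in each of the finitely many flat balls. There $\Gamma_{u_j}$ is $(M_mr^2,\eta_mr^2)$-small, and the numbers $\eta_mr^2$ add up to at most $\eta/3$. By Lemma \ref{nearK}, the part of $\Gamma_{u_j}\cap\bar B_1$ outside the finite cover has $\cH^2_\infty$ at most $\eta/3$ for large $j$. So $\Gamma_{u_j}\cap\bar B_1$ is $(M,\eta)$-small with $M$ independent of $j$, a contradiction. \qed

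\medskip
{\sl Proof of Theorem \ref{Main}:} First let $u\in\cS_\Lambda(4)$, and apply Proposition \ref{onestep} with $\eta=1/8$. Apart from a set of area at most $M$, the set $\Gamma_u\cap\bar B_1$ is covered by balls $B_{r_i}(z_i)$ that meet $\bar B_1$ and satisfy $\sum r_i^2\le1/4$. Each $u_{z_i,r_i}$ again belongs to $\cS_\Lambda(4)$, so the step can be repeated. After $k$ steps the remaining balls have $\sum r^2\le4^{-k}$, so the points that remain forever form an $\cH^2$ null set. Hence
\begin{equation}\label{final}
\cH^2(\Gamma_u\cap\bar B_1)\le M\sum_{k\ge0}4^{-k}\le2M.
\end{equation}

Now let $u$ be as in the theorem. If $n=2$, we regard $u$ as a function of three variables. Put $m=\|u\|_{L^2(B_2)}$. By Lemma \ref{local}, $E(z,1/4)\le Cm^2$ for $z\in\bar B_{5/4}$. By hypothesis, $H(z_0,1/4)\ge c\Lambda_0^{-2}m^2$ for some $z_0\in B_1$.

A lower bound for $H(z,1/4)/m^2$ gives an upper bound for $N(z,1/4)$. By Lemma \ref{doubling} it then gives a lower bound for $H(z,1/16)/m^2$, and so for $H(\tilde z,1/4)/m^2$ when $|\tilde z-z|\le1/16$. After a bounded number of such steps, $N(z,1/4)\le N_0(\Lambda_0)$ throughout $\bar B_{5/4}$. By Lemma \ref{doubling}, $u_{z,1/16}\in\cS_\Lambda(4)$ for all $z\in B_1$, with $\Lambda=\Lambda(\Lambda_0)$. The estimate follows from (\ref{final}) and a covering of $B_1$.

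A non-trivial solution in a connected open set vanishes on no ball, so the estimate applies near each point after rescaling. Since $\partial\{u>0\}\subset\Gamma_u$, the set $\{u>0\}$ has locally finite perimeter. \qed

\section{Solutions with Many Cross Singularities.}

{\sl Proof of Theorem \ref{Example}:} We construct a periodic planar solution by Schauder's theorem. As in \cite{AW}, a constant is subtracted to force a zero at a point of symmetry.

On the cylinder $(\R/2\mathbb Z)\times\R$, the fundamental solution of $-\Delta$ is
$$\mathcal G(x)=-\frac1{4\pi}\log(\cosh\pi x_2-\cos\pi x_1).$$
We choose $a_0$ small, $a_1$ large, and then $R$ large. Let $\mathcal K$ be the set of functions $0\le f\le1$ on the cylinder with the following properties:
\begin{itemize}
\item $f$ is even in both variables, and non-increasing in $x_1\in[0,1]$ and in $x_2\ge0$;
\item $f=0$ for $|x_2|>R$, and $a_0\le\int f\le a_1$.
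\end{itemize}
This set is convex, and compact in $L^1$.

For $0<\epsilon\le1$ and $f\in\mathcal K$, put $\Psi=\mathcal G*f+\epsilon\cos\pi x_1$. This $C^1$ function is even in both variables and tends to $-\infty$ as $|x_2|\to\infty$. By reflection, $\partial_1\Psi<0$ for $0<x_1<1$ and $\partial_2\Psi<0$ for $x_2>0$. We have $\partial_1\mathcal G\in L^1$ and $|\nabla\mathcal G|\le C(1+1/|x|)$. So, with $a=\int f$ and $\bar\Psi$ the mean of $\Psi$ in $x_1$,
\begin{equation}\label{cyl}
|\partial_1\Psi|\le C,\qquad|\partial_2\Psi|\le C(\sqrt a+a),\qquad\bar\Psi'(s)=-\frac14\int_{|x_2|<s}f\quad(s>0),
\end{equation}
where $C$ is absolute.

Let $\kappa_i$ be the level with $|\{\Psi>\kappa_i\}|=a_i$. Let $\kappa$ be the point of $[\kappa_1,\kappa_0]$ closest to $\Psi(1,0)$, and put $\mathcal F(f)=\chi_{\{\Psi>\kappa\}}$. The bound on the area implies $\Psi(1,a_1/4)\le\kappa$. Also $\bar\Psi'(s)\le-a_0s/(4R)$ for $0<s\le R$, so $\Psi(0,R)<\kappa$ if $R$ is large. Thus $\mathcal F$ maps $\mathcal K$ into itself. It is continuous because the level sets of $\Psi$ are null.

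Let $f$ be a fixed point and $U=\Psi-\kappa$, and write $\{U>0\}=\{|x_2|<b(x_1)\}$.

{\bf Claim:} {\sl $U(1,0)=0$.}

{\sl Proof of the claim:} If $U(1,0)<0$, then $a=a_1$ and $b(0)\ge a_1/4$. By (\ref{cyl}),
$$0=U(0,b(0))\le U(1,0)+C-a_1b(0)/8,$$
which is impossible for large $a_1$.

If $U(1,0)>0$, then $a=a_0$ and $b$ is a positive $C^1$ function. Put $w(s)=-\partial_1U(s,b(s))$, which is positive on $(0,1)$. By (\ref{cyl}), $-b'\ge ca_0^{-1/2}w$ there. Differentiating the convolution gives
$$w(s)\ge\int_0^1\big[\mathcal G(s-\sigma,b(s)-b(\sigma))-\mathcal G(s+\sigma,b(s)-b(\sigma))\big](-b'(\sigma))\,d\sigma.$$
The bracket is non-negative. It is at least $c$ for $s,\sigma\in[\frac14,\frac34]$, where $b\le a_0\le1$. So the positive minimum of $w$ over this interval is at least $ca_0^{-1/2}$ times itself. This is impossible for small $a_0$, and the claim follows.

\smallskip
Let $\epsilon\to0$ along a sequence. In the limit we get $f\in\mathcal K$ and $U=\mathcal G*f-(\mathcal G*f)(1,0)$. We still have $\partial_2U<0$ for $x_2>0$, so $\{U=0\}$ is null and $f=\chi_{\{U>0\}}$. Thus $U$ is a periodic solution of (\ref{Eq}) in $\R^2$, with $U=-\frac a4|x_2|+O(1)$. By symmetry $(1,0)\in\Sigma(U)$.

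The function $-\partial_2U$ is positive and superharmonic in $\{x_2>0\}$. By Hopf's lemma $U(1,s)\le-cs^2$ for small $s$, so $(1,0)$ is not degenerate.

A non-trivial homogeneous solution $r^2\phi(\vartheta)$ satisfies $\phi''+4\phi=-\chi_{\{\phi>0\}}$, and $\phi'^2+4\phi^2+2\phi^+$ is a positive constant. Its negative arcs have length $\pi/2$, and its positive arcs have a common length in $(0,\pi/2)$. So $\pi$ is not a period of $\phi$. Since all blow-ups at $(1,0)$ are even, case (2) of Proposition \ref{MWprop} is excluded too.

We are therefore in case (1), and $(1,0)$ is a cross singularity. In $\R^n$, the solutions $u_k(x)=k^{-2}U(kx_1,kx_2)$ have a cross singularity wherever $x_2=0$ and $kx_1$ is an odd integer. They also satisfy $ku_k\to-\frac a4|x_2|$ uniformly. \qed

\end{document}
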